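\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}

\def\E{\mathbb{E}} \def\P{\mathbb{P}} \def\Z{\mathbb{Z}}
\def\DD{\mathcal{D}} \def\LL{\mathfrak{L}}
\def\ee{\mathrm{e}} \def\dd{\mathrm{d}} \def\eps{\varepsilon}
\def\dist{\mathrm{dist}} \def\tv{\mathrm{TV}}
\def\Ent{\mathrm{Ent}} \def\Amb{\mathrm{Amb}}
\renewcommand{\le}{\leqslant} \renewcommand{\ge}{\geqslant}

\begin{document}

\title[Entropy decay implies stable ergodicity]{Entropy decay implies stable ergodicity for particle systems, with applications to context-dependent DNA substitution models}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Interacting particle systems, Perturbations, Logarithmic Sobolev inequalities, Coupling, Nucleotide substitution models}

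\subjclass[2020]{60K35, 60J25, 82C22, 92D20}

\begin{abstract}
We consider interacting particle systems with finite range and positive rates on a graph of polynomial growth. Suppose that one invariant measure satisfies a logarithmic Sobolev inequality, or only that the relative entropy with respect to this measure decays exponentially. We prove that every small perturbation of the system is then exponentially ergodic, and that its semigroup contracts Lipschitz seminorms. No reversibility, monotonicity, translation invariance or Gibbs property is assumed. No coupling is assumed either: the proof produces a local one, from an information-theoretic count of the sites where the initial condition is remembered. The result covers irreversible perturbations of Glauber dynamics in the whole Dobrushin--Shlosman regime, and perturbations of DNA substitution models with a Markov equilibrium, however strong the influence of the context.
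\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and motivations}

This paper asks when the ergodicity of an interacting particle system survives a small change of its rates, made at all sites at once. The present section is informal, and precise definitions are given in section~\ref{s:def}.

\subsection{Particle systems and convergence to equilibrium}

Each \textit{site} of a graph carries a \textit{state} from a finite set. The resulting \textit{configuration} evolves through local \textit{rules}, each of which is applied when its own Poisson clock rings. The system has \textit{positive rates} if every site jumps to every state at a rate bounded from below. It is \textit{ergodic} if its distribution converges to a limit which does not depend on the initial configuration.

There are two main ways to prove ergodicity. One can couple the evolutions issued from different configurations so that they coalesce. Or, when an invariant measure $\mu$ is known, one can show that the relative entropy with respect to $\mu$ decays, typically by a logarithmic Sobolev inequality. The second method applies to strongly interacting systems for which no coalescing coupling is in sight. Examples are Glauber dynamics under the Dobrushin--Shlosman mixing condition~\cite{StrZeg}, and systems with positive rates and an invariant product measure~\cite{MarTaa}.

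\subsection{Perturbed particle systems}

B\'erard and Piau~\cite{BerPia1}, motivated by models of DNA evolution, consider the general problem of transferring ergodicity, rates of convergence and decay of correlations from a system to its small perturbations. The known results are of two kinds.

\begin{enumerate}
\item Some hypothesis beyond ergodicity is needed, as the critical Ising model shows. For quantum Markov semigroups, even rapid mixing can be destroyed by weak local perturbations. See~\cite{MRSCT}, which also gives sufficient conditions for stability, some of them involving entropy inequalities.
\item Stability holds for systems of independent sites~\cite[Theorem I.4.1]{Lig}, for RN+YpR substitution models~\cite{BerPia1}, and for systems with positive rates and a suitable coupling from the past~\cite{BerPia2}. Exponential ergodicity is stable for attractive spin systems, by Crawford and De Roeck~\cite{CraDeR}, and for one-dimensional probabilistic cellular automata with positive rates, by B\'erard~\cite{Ber}.
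\end{enumerate}

In each result of the second kind, a coupling is supplied by the hypothesis, by a partial order, or by the geometry of the line. Without a coupling, rapid mixing implies that a perturbation moves local observables only slightly~\cite{CLMP}, but this does not give uniqueness of the perturbed equilibrium. The entropy method does not transfer directly either, because the perturbed invariant measure is unknown, and typically singular with respect to $\mu$. Even for reversible dynamics in the uniqueness regime, stability under irreversible perturbations appears in~\cite{CraDeRSch} as a possible conjecture.

Our main result is that, for systems with finite range and positive rates on a graph of polynomial growth, \textit{exponential decay of the relative entropy is enough: all small perturbations are exponentially ergodic}. The hypothesis bears on a single measure, which need not be Gibbsian, and it involves no uniformity over boundary conditions. Both the system and the perturbation may be irreversible and may vary from site to site. The perturbation may link arbitrarily distant sites.

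\subsection{Ambiguous sites}

Start the system from two configurations which differ only at a site $x$. Show an observer the whole configuration at time $t$, together with the clocks outside a large ball $D$. We call $x$ \textit{ambiguous} if, for some such pair, the observer has a non-negligible chance of telling the two evolutions apart. (The word is borrowed from~\cite{BerPia1}, where it qualifies transitions.) If the center of $D$ is not ambiguous, the two evolutions can be coupled so that, with high probability, they coalesce while using the same clocks outside $D$. Such a coupling is unaffected by what a perturbation does far away, and stability follows.

Convergence of the finite marginals does not rule out ambiguous sites, since the change at $x$ might be stored in long-range correlations. We rule them out in three steps.

First, entropy decay shows that, if the sites near $x$ are forgotten from a typical initial configuration, then $x$ is forgotten from every initial configuration. Second, information about the early noise in a ball can only survive through the ambiguous sites of a thin shell around this ball. Since the rates are positive, the noise modifies all sites independently. Hence the sites of the ball which are typically remembered cannot be much more numerous than the ambiguous sites of the shell. Third, these two facts say that the set of ambiguous sites expands rapidly, and polynomial growth then forces it to avoid the center of $D$.

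Several ingredients are classical. Comparing a bulk entropy with a boundary term goes back to Holley~\cite{Hol}, and the passage from entropy to uniform convergence to~\cite{HolStr,StrZeg}. The last stage of the proof is a finite-time criterion of Dobrushin type, in the spirit of~\cite{AizHol,MaeShl}.

\subsection{Organization of the paper}

The systems, their perturbations and our hypotheses are defined in section~\ref{s:def}. The theorems are stated in section~\ref{s:stat} and proved in section~\ref{s:proof}. Section~\ref{s:appli} deals with substitution models and Glauber dynamics, and discusses the limits of the results.

\section{Formal setting}\label{s:def}

\subsection{Preliminary definitions and notations}

Let $V$ be the vertex set of a finite or countable connected graph, with distance $\dist$ and closed balls $B(x,R)$. Throughout the paper, we assume that there are a constant $\kappa$ and an integer $d\ge1$ such that
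$$
\#B(x,R)\le\kappa R^d\qquad(x\in V,\ R\ge1).
$$
For $W\subset V$, let $W^{+R}$ be the set of sites at distance at most $R$ from $W$.

Let $S$ be a finite set. We write $\pi_W$ for the projection of $S^V$ onto $S^W$, and $\xi^{x,s}$ for the configuration $\xi$ with the state of $x$ replaced by $s$. For a function $f$ on $S^V$ and a finite set $W$, let
$$
\Delta_xf:=\sup_{\xi,s}|f(\xi^{x,s})-f(\xi)|,
\qquad
f^{[W]}(\xi):=\max\{f(\zeta)\,;\,\zeta=\xi\text{ outside }W\}.
$$
Let $\DD$ be the space of continuous functions such that $\sum_x\Delta_xf$ is finite. It contains the \textit{local} functions, which depend on finitely many sites.

The total variation distance $\tv(\nu,\nu')$ is the supremum of $|\nu(E)-\nu'(E)|$ over events $E$. When an argument of $\tv$ is a random variable, it stands for its distribution. We write $H(\nu|\mu)$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information. We use their standard properties~\cite{CovTho}, among them Pinsker's inequality $H(\nu|\mu)\ge2\,\tv(\nu,\mu)^2$.

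\subsection{Specifications by transition rules}

We are given a countable list of rules. Rule $i$ consists of a finite nonempty \textit{support} $A_i\subset V$, a map $\varphi_i:S^V\to S^V$ which reads and modifies only the sites of $A_i$, and a \textit{rate} $r_i\ge0$. The generator is
$$
\LL f:=\sum_ir_i\,(f\circ\varphi_i-f).
$$
The following conditions of finite range and positive rates are always in force, with constants $\rho\ge1$, $\Lambda\ge1$ and $0<\delta\le1$.

\begin{quote}
(FR) If $r_i>0$, the diameter of $A_i$ is at most $\rho$. For every site $x$, the rules whose support contains $x$ have total rate at most $\Lambda$.

(PR) For every site $x$ and state $s$, the list contains a rule with support $\{x\}$, map $\xi\mapsto\xi^{x,s}$ and rate at least $\delta$. We call it the \textit{reset} $(x,s)$.
\end{quote}

\begin{definition}[Perturbations]
A perturbation is a second family of nonnegative rates $(r'_i)$ for the same list of rules. Its size is
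$$
\eps:=\sup_{x\in V}\ \sum_{i\,:\,x\in A_i}|r'_i-r_i|\,\#A_i.
$$
Objects attached to the perturbed system carry a prime.
\end{definition}

Rules with $r_i=0$ may have arbitrary finite supports, so a perturbation can add transitions of any range.

\begin{remark}\label{r:rates}
Consider a system given by bounded jump rates $c(x,s,\xi)\ge2\delta$ of finite range. It satisfies \textup{(FR)} and \textup{(PR)}: use resets of rate $\delta$, and one further rule for each site, new state and local pattern. Changing each jump rate by at most $\eps_1\le\delta$, within the same range, is a perturbation of size $O(\eps_1)$.
\end{remark}

\subsection{Dynamics based on Poisson processes}

Let $\Psi=(\Psi_i)$ be independent Poisson processes with rates $r_i$, called the clocks. The process $X^\xi$ starts from $\xi$ and undergoes $\varphi_i$ at each ring of $\Psi_i$. Its semigroup is $(P_t)$. A clock is \textit{inside} a set $W$ if $A_i\subset W$. We write $\Psi^W_t$ for the restriction to $[0,t]$ of the clocks which are \textit{not} inside $W$.

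A \textit{path} from $x$ to $y$ before time $t$ is a sequence of sites $x=y_0,\ldots,y_n=y$, with $n\ge0$, together with rings at times $t_1<\cdots<t_n\le t$, such that the support of the rule ringing at $t_k$ contains $y_{k-1}$ and $y_k$. The expected number of these paths is $\ee^{t\Gamma}(x,y)$, where $\Gamma$ is the symmetric matrix
$$
\Gamma(x,y):=\sum_{i\,:\,x,y\in A_i}r_i.
$$
Let $a:=\Lambda\kappa\rho^d\ee^\rho$. Then $\sum_y\Gamma(x,y)\ee^{\dist(x,y)}\le a$, and therefore
\begin{equation}\label{e:cone}
\sum_{y\notin B(x,R)}\ee^{t\Gamma}(x,y)\le\ee^{at-R}.
\end{equation}
We use~\eqref{e:cone} through the following \textit{comparison principle}. Consider two constructions, and a set $W$ which contains the sites where their initial configurations differ and the supports of the rules whose clocks differ. Then the two constructions agree at site $y$ and time $t$, unless a path made of common rings leads from $W$ to $y$ before time $t$.

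For a perturbation of finite size $\eps$, one has $\Gamma'\le\Gamma+\Gamma_1$, where $\Gamma_1$ is symmetric and nonnegative, with row sums at most $\eps$. Thus both constructions are well defined. They yield Feller semigroups which preserve $\DD$, and whose generators are given on $\DD$ by the formula above, see~\cite[Theorem I.3.9]{Lig} and~\cite{Swa}. Invariant probability measures exist by compactness. By the comparison principle,
\begin{equation}\label{e:lip}
\Delta_xP'_tf\le\sum_y\ee^{t\Gamma'}(x,y)\,\Delta_yf\qquad(f\in\DD).
\end{equation}

\subsection{Entropy decay and recovery}

Let $\mu$ be an invariant probability measure of the unperturbed system, and let $K$ and $\alpha$ be positive constants. Write $\Ent(f):=\mu(f\log f)-\mu(f)\log\mu(f)$.

\begin{definition}[Logarithmic Sobolev inequality]
The measure $\mu$ satisfies \textup{(LS)} if, for every local function $f$,
$$
\alpha\,\Ent(f^2)\le\sum_ir_i\,\mu\big((f\circ\varphi_i-f)^2\big).
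$$
\end{definition}

\begin{definition}[Entropy decay]
The measure $\mu$ satisfies \textup{(ED)} if, for every probability measure $\nu$ and time $t\ge0$,
$$
H(\nu P_t|\mu)\le K\ee^{-\alpha t}H(\nu|\mu).
$$
\end{definition}

\begin{definition}[Recovery]
The measure $\mu$ satisfies \textup{(R)} if, for every measurable $f:S^V\to[0,1]$, finite set $W$ and time $t\ge0$,
$$
\mu\big((P_tf)^{[W]}\big)\le\mu(f)+K\,\#W\,\ee^{-\alpha t}.
$$
\end{definition}

Property (R) says that a sample of $\mu$, tampered with on $W$ in an arbitrary way, returns to equilibrium within a time of order $\log\#W$. Up to changes of the constants, (LS) implies (ED) by lemma~\ref{l:ls}, and (ED) implies (R) by lemma~\ref{l:rec}.

\section{Statement of the main results}\label{s:stat}

In theorems~\ref{t:ergod}, \ref{t:contr} and~\ref{t:corr}, we assume that the unperturbed system satisfies (FR) and (PR), and that one of its invariant measures $\mu$ satisfies (LS), (ED) or (R). The positive constants $\eps_0$, $C$ and $c$ depend only on $\kappa$, $d$, $\#S$, $\rho$, $\Lambda$, $\delta$, $K$ and $\alpha$.

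\begin{theorem}[Stability of ergodicity]\label{t:ergod}
Every perturbation of size at most $\eps_0$ has a unique invariant probability measure $\mu'$. For every configuration $\xi$, finite set $W$ and time $t\ge0$,
$$
\tv\big(\pi_WX'^{\,\xi}_t,\pi_W\mu'\big)\le C\,\#W\,\ee^{-ct}.
$$
\end{theorem}

When $V$ is finite, the perturbed mixing time is thus $O(\log\#V)$, for perturbations whose size does not shrink with $\#V$. Theorem~\ref{t:ergod} follows from a stronger statement, which to our knowledge is new even for the unperturbed system.

\begin{theorem}[Contraction]\label{t:contr}
For every perturbation of size at most $\eps_0$, there are nonnegative matrices $k_t$, with row sums and column sums at most $C\ee^{-ct}$, such that
$$
\Delta_xP'_tf\le\sum_yk_t(x,y)\,\Delta_yf\qquad(f\in\DD,\ x\in V,\ t\ge0).
$$
In particular, $\tv\big(X'^{\,\xi}_t,X'^{\,\zeta}_t\big)\le C\ee^{-ct}$ whenever $\xi$ and $\zeta$ differ at a single site.
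\end{theorem}

The last bound concerns entire configurations, and not only their finite marginals. The next theorem shows that (R) is the exact condition for this conclusion.

\begin{theorem}[Characterization]\label{t:equiv}
Under \textup{(FR)} and \textup{(PR)}, the following are equivalent.
\begin{enumerate}
\item Some invariant measure satisfies \textup{(R)}.
\item The supremum of $\tv(X^\xi_t,X^\zeta_t)$, over the pairs $\xi,\zeta$ which differ at a single site, decays exponentially in $t$.
\item The conclusion of theorem~\ref{t:contr} holds for some positive $\eps_0$, $C$ and $c$.
\end{enumerate}
These properties are inherited by all small enough perturbations of finite range.
\end{theorem}

\begin{theorem}[Perturbed equilibrium and decay of correlations]\label{t:corr}
For every perturbation of size $\eps\le\eps_0$ and every finite set $W$,
$$
\tv(\pi_W\mu',\pi_W\mu)\le C\eps\,\#W.
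$$
Assume moreover that the rules with $r'_i>0$ have supports of diameter at most $\rho'$. Then, for all disjoint finite sets $W_1$ and $W_2$,
$$
\tv\big(\pi_{W_1\cup W_2}\mu',\pi_{W_1}\mu'\otimes\pi_{W_2}\mu'\big)
\le C'(\#W_1+\#W_2)\,\ee^{-c'\dist(W_1,W_2)},
$$
where the positive constants $C'$ and $c'$ depend on $\rho'$ as well.
\end{theorem}

\section{Proof of the main results}\label{s:proof}

Section~\ref{ss:rec} reduces (ED) to (R), and section~\ref{ss:amb} defines ambiguous sites. The three steps described in the introduction occupy sections~\ref{ss:worst}, \ref{ss:count} and~\ref{ss:elim}. The perturbation first appears in section~\ref{ss:enda}, where theorems~\ref{t:ergod}, \ref{t:contr} and~\ref{t:equiv} are proved. Theorem~\ref{t:corr} is proved in section~\ref{ss:endb}. The classical passage from (LS) to (ED) is left for section~\ref{ss:ls}.

The positive constants $C$ and $c$ may change from line to line. They depend only on the parameters listed in section~\ref{s:stat}.

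\subsection{From entropy decay to recovery}\label{ss:rec}

We begin with a finite energy property, valid for every invariant measure $\mu$.

\begin{lemma}\label{l:energy}
Let $W$ be a set of $n$ sites and let $0<h\le1$. There is a probability measure $\tilde\mu$ such that $\tv(\tilde\mu,\mu)\le\Lambda nh$ and, for every measurable $f\ge0$,
$$
\tilde\mu\big(f^{[W]}\big)\le\left(\frac{\ee^\Lambda}{\delta h}\right)^n\mu(f).
$$
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:energy}]
Start the process from $\mu$, and let $J$ be the set of rules whose support meets $W$. Let $E$ be the event that no clock of $J$ rings during $[0,h]$, so that $\P[E]\ge\ee^{-\Lambda nh}$. Let $\tilde\mu$ be the distribution of $X_h$ given $E$. Then $\tv(\tilde\mu,\mu)\le1-\P[E]\le\Lambda nh$.

For $\omega$ in $S^W$, let $E_\omega$ be the event that, during $[0,h]$, each reset $(x,\omega(x))$ with $x\in W$ rings exactly once and no other clock of $J$ rings. These events are disjoint, and $\P[E_\omega]\ge(\delta h)^n\P[E]\ge(\delta h\ee^{-\Lambda})^n$. The rules outside $J$ neither read nor modify $W$. Hence, given $E_\omega$, $X_h$ is distributed as a sample of $\tilde\mu$ overwritten by $\omega$ on $W$. The result follows from $\mu(f)\ge\sum_\omega\E[f(X_h);E_\omega]$, since a sum over $\omega$ is at least the corresponding maximum.
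\end{proof}

\begin{lemma}\label{l:rec}
Property \textup{(ED)} implies property \textup{(R)}.
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:rec}]
Let $n:=\#W\ge1$. Choose a measurable map $\Theta$, which modifies configurations on $W$ only, such that $(P_tf)\circ\Theta=(P_tf)^{[W]}$. Take $\tilde\mu$ from lemma~\ref{l:energy} with $h=\ee^{-t}$, and let $\nu$ be its image by $\Theta$. Since $\nu(g)\le\tilde\mu(g^{[W]})$ for every $g\ge0$, the density of $\nu$ with respect to $\mu$ is at most $(\ee^{\Lambda+t}/\delta)^n$. Thus $H(\nu|\mu)\le Cn(1+t)$. By (ED) and Pinsker's inequality,
$$
\mu\big((P_tf)^{[W]}\big)\le\Lambda n\ee^{-t}+\nu P_t(f)
\le\Lambda n\ee^{-t}+\mu(f)+\big(Cn(1+t)\ee^{-\alpha t}\big)^{1/2}.
$$
The right-hand side is at most $\mu(f)+Cn\ee^{-ct}$.
\end{proof}

From now until the end of section~\ref{ss:endb}, we assume that $\mu$ satisfies (R).

\begin{lemma}\label{l:mix}
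For every $\xi$, finite $W$ and $t\ge0$, $\tv(\pi_WX^\xi_t,\pi_W\mu)\le C\,\#W\,\ee^{-ct}$.
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:mix}]
Let $f$ be the indicator of an event which depends on $W$ only, and let $R:=(a+1)t+1$. Given any $\zeta$, compare $\xi$ with the configuration equal to $\xi$ on $W^{+R}$ and to $\zeta$ elsewhere. By~\eqref{e:cone},
$$
P_tf(\xi)\le(P_tf)^{[W^{+R}]}(\zeta)+\#W\,\ee^{-t}.
$$
Integrate over $\zeta$ with respect to $\mu$, then use (R) and $\#W^{+R}\le\kappa R^d\,\#W$.
\end{proof}

\subsection{Ambiguous sites}\label{ss:amb}

Fix a site $o$ and a large number $L$. Whenever $L$ is required to be large, the threshold depends only on the parameters listed in section~\ref{s:stat}. Let
$$
D:=B\big(o,(2d+3)\ee^L\big),\qquad
\theta:=\ee^{-\sqrt L},\qquad
\tau:=L^2,\qquad
T:=L^{q},\qquad q:=3^{2d+2}.
$$
Note that $\#D\le C\ee^{dL}$.

\begin{definition}[Ambiguous sites]
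The observation at time $t$ is $O^\xi_t:=(X^\xi_t,\Psi^D_t)$. For every site $x$, let
$$
\gamma_x^t(\xi):=\max_{s\in S}\tv\big(O^\xi_t,O^{\xi^{x,s}}_t\big),
\qquad
w_x(t):=\sup_\xi\gamma^t_x(\xi).
$$
The set of ambiguous sites at time $t$ is $\Amb(t):=\{x\,;\,w_x(t)>\ee^{-L^2/2}\}$.
\end{definition}

The function $\gamma^t_x$ is measurable, because total variation can be computed on a countable generating algebra. The observation at a later time is obtained from $O^\xi_t$ through a Markov kernel which does not depend on $\xi$. Hence $\gamma^t_x$ and $w_x(t)$ are nonincreasing in $t$. If $\xi$ and $\zeta$ agree outside a finite set $W$, changing one site at a time gives
\begin{equation}\label{e:tri}
\tv(O^\xi_t,O^\zeta_t)\le\sum_{y\in W}(\gamma^t_y)^{[W]}(\xi)\le\sum_{y\in W}w_y(t).
\end{equation}

\begin{lemma}\label{l:basic}
Let $x$ be a site, let $t,u,R\ge0$, and let $B:=B(x,R)$.
\begin{enumerate}
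\item $\gamma_x^{u+t}\le\ee^{au-R}+\sum_{y\in B}P_u\big((\gamma^t_y)^{[B]}\big)$.
\item $w_x(u+t)\le\ee^{au-R}+w_x(u)\sum_{y\in B}w_y(t)$.
\item If $x\in D$ and $\xi=\zeta$ on $D^{+2R}$, then $\gamma^t_x(\xi)\le\gamma^t_x(\zeta)+4\,\#D^{+R}\,\ee^{at-R}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:basic}]
Run the processes issued from $\xi$ and $\xi^{x,s}$ with the same clocks. At time $u$ they agree outside $B$, except with probability at most $\ee^{au-R}$. Conditioning on the rings before time $u$ and applying~\eqref{e:tri} proves (1).

For (2), let $F$ be a function of the observation at time $u+t$, with values in $[0,1]$. By the Markov property, $\E[F(O^\xi_{u+t})]=\E[f(O^\xi_u)]$, where $f$ takes values in $[0,1]$ and does not depend on $\xi$. Changing the configuration argument of $f$ at a site $y$ changes $f$ by at most $w_y(t)$. Let $f_0$ be the minimum of $f$ over all modifications of this argument on $B$, so that $0\le f-f_0\le\sum_{y\in B}w_y(t)$. When $\xi$ is replaced by $\xi^{x,s}$, the expectation of $f-f_0$ changes by at most $w_x(u)\sum_{y\in B}w_y(t)$. The expectation of $f_0$, which does not read $B$, changes by at most $\ee^{au-R}$.

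For (3), let $Z^\xi:=(\pi_{D^{+R}}X^\xi_t,\Psi^D_t)$. Let $\hat X$ be the process issued from $\xi$ with the clocks inside $D$ deleted, so that $\hat X_t$ is a function of $\Psi^D_t$. Outside $D^{+R}$, both $X^\xi_t$ and $X^{\xi^{x,s}}_t$ agree with $\hat X_t$, except with probability at most $\#D\,\ee^{at-R}$. Therefore
$$
\tv\big(O^\xi_t,O^{\xi^{x,s}}_t\big)\le\tv\big(Z^\xi,Z^{\xi^{x,s}}\big)+2\,\#D\,\ee^{at-R}.
$$
Moreover $Z^\xi=Z^\zeta$ and $Z^{\xi^{x,s}}=Z^{\zeta^{x,s}}$, unless a path enters $D^{+R}$ from outside $D^{+2R}$. This has probability at most $\#D^{+R}\,\ee^{at-R}$. Finally, $\tv(Z^\zeta,Z^{\zeta^{x,s}})\le\gamma^t_x(\zeta)$.
\end{proof}

\subsection{From typical to arbitrary configurations}\label{ss:worst}

\begin{lemma}\label{l:worst}
Let $L$ be large, $\tau\le t\le T$ and $B(x,t^4)\subset D$. If $\mu(\gamma_y^{2t})\le\theta$ for every $y$ in $B(x,t^4)$, then $x\notin\Amb(t^3)$.
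\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:worst}]
Call a quantity \textit{negligible} if, for every $p$, it is $O(L^{-p})$, uniformly in $t$ and in the sites involved. Part (1) of lemma~\ref{l:basic} with $R=u^2$, followed by (R), shows that, for every site $z$, finite set $W$ and times $u$ and $v$,
\begin{equation}\label{e:shrink}
\mu\big((\gamma_z^{u+v})^{[W]}\big)\le\ee^{au-u^2}
+\sum_{y\in B(z,u^2)}\Big(\mu\big((\gamma_y^v)^{[B(z,u^2)]}\big)+K\,\#W\,\ee^{-\alpha u}\Big).
\end{equation}
This replaces a worst case over $W$ by a worst case over a much smaller ball. Two uses of~\eqref{e:shrink} lead from a neighborhood of $D$ to a ball so small that finite energy suffices. We begin with the smallest scale, and set $\sigma:=(\log L)^2$.

Let $y\in B(x,t^4)$ and let $W$ be a ball of radius $\sigma^2$, with $n\le\kappa\sigma^{2d}$ sites. Lemma~\ref{l:energy} with $h=\ee^{-\sigma}$ gives
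$$
\mu\big((\gamma^{2t}_y)^{[W]}\big)\le\Lambda n\ee^{-\sigma}+(\ee^{\Lambda+\sigma}/\delta)^n\,\theta.
$$
This is negligible, since $n\sigma$ is bounded by a power of $\log L$.

Next, use~\eqref{e:shrink} with $u=\sigma$ and $v=2t$. It shows that $\mu((\gamma_z^{2t+\sigma})^{[W]})$ is negligible for every $z$ in $B(x,t^4-\sigma^2)$ and every ball $W$ of radius $\tau^2$.

Now let $R:=16t^2$ and $W:=D^{+2R}$, so that $\#W\le C\ee^{dL}$. Use~\eqref{e:shrink} with $u=\tau$ and $v=2t+\sigma$. Since $2t+\sigma+\tau\le4t$ and $\sigma^2+\tau^2\le t^4/2$, it shows that $\mu((\gamma_z^{4t})^{[W]})$ is negligible for every $z$ in $B(x,t^4/2)$. By part (3) of lemma~\ref{l:basic}, for every $\zeta$,
$$
w_z(4t)\le(\gamma_z^{4t})^{[W]}(\zeta)+4\,\#W\,\ee^{4at-R}.
$$
Integrating over $\zeta$ shows that $w_z(4t)$ is negligible. Since $R$ is bounded by a fixed power of $L$, we get $w_z(4t)\le1/(2\kappa R^d)$ for every $z$ in $B(x,t^4/2)$.

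It remains to amplify this bound. Let $k:=\lceil t\rceil$, so that $kR\le t^4/2$. For $0\le j\le k$, let $M_j$ be the maximum of $w_z(4jt)$ over $z$ in $B(x,(k-j)R)$. Then $M_0\le1$, and part (2) of lemma~\ref{l:basic} gives $M_{j+1}\le\ee^{4at-R}+M_j/2$. As $4kt\le t^3$ and $t\ge L^2$,
$$
w_x(t^3)\le M_k\le2^{-t}+2\ee^{4at-16t^2}\le\ee^{-L^2/2}.
$$
Thus $x$ is not ambiguous at time $t^3$.
\end{proof}

\subsection{Controlling the number of remembered sites}\label{ss:count}

Let $m:=L^4$, and define the shells $\Sigma(R):=B(o,R+m)\setminus B(o,R-m)$.

\begin{lemma}\label{l:count}
Let $L$ be large, $\tau\le t\le T$ and $m\le R\le(2d+3)\ee^L-m$. Let $n:=\#(\Sigma(R)\cap\Amb(t))$.
\begin{enumerate}
\item If $n=0$, then $w_o(2t)\le\ee^{-L}$.
\item At most $C\theta^{-3}(n+1)$ sites $x$ of $B(o,R)$ satisfy $\mu(\gamma_x^{2t})>\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:count}]
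By monotonicity, we may replace the time $2t$ by $\tau+t$. Let
$$
B:=B(o,R),\quad B_0:=B(o,R-m),\quad\Sigma:=\Sigma(R),\quad F:=\Sigma\cap\Amb(t).
$$
Fix a configuration $\xi$ and a state $s$, and write $X:=X^\xi$ and $O:=O^\xi_{\tau+t}$. Let $h:=\theta/(2\Lambda)$. For $x$ in $B$, let $N_x$ be the indicator that the reset $(x,s)$ rings during $[0,h]$. The components of $N:=(N_x)_{x\in B}$ are independent, and $N$ is independent of $G:=\Psi^B_\tau$. In this proof, $\eta$ denotes various quantities bounded by $C\ee^{-cL^2}$. Such a bound absorbs any factor $\#D$.

\smallskip
\textit{Step 1: the inner ball forgets.}
Construct $\tilde X$ as $X$, after replacing the clocks which are not inside $B$ by independent copies. Then $\tilde X_\tau=X_\tau$ on $B_0$, except with probability at most $\#B_0\,\ee^{a\tau-m+\rho}\le\eta$. The pair $(N,\tilde X)$ is independent of $G$. By lemma~\ref{l:mix} and the Markov property at time $h$, the distribution of $\pi_{B_0}\tilde X_\tau$ given $N$ is within $\eta$ of $\pi_{B_0}\mu$.

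Hence the distribution of $(N,G,\pi_{B_0}X_\tau)$ is within $\eta$ of the product of the distribution of $(N,G)$ with $\pi_{B_0}\mu$. Conditionally on $(N,G)$, use a maximal coupling. This yields a random variable $U$ with distribution $\pi_{B_0}\mu$, independent of $(N,G)$, such that $\P[U\ne\pi_{B_0}X_\tau]\le\eta$. We construct $U$ from the rings before time $\tau$ and an additional independent variable.

\smallskip
\textit{Step 2: only the sites of $F$ matter.}
Fix a state $s_0$. Let $\hat X$ be the process issued from $\xi$ overwritten by $s_0$ on $B$, with the clocks inside $B$ deleted. Then $\hat X_\tau$ is determined by $G$ and by the restriction of $\xi$ to $V\setminus B$. It agrees with $X_\tau$ outside $B(o,R+m)$, except with probability at most $\#B\,\ee^{a\tau-m}\le\eta$. Define the configuration
$$
Y:=\begin{cases}
U&\text{on }B_0,\\
X_\tau&\text{on }F,\\
s_0&\text{on }\Sigma\setminus F,\\
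\hat X_\tau&\text{outside }B(o,R+m).
\end{cases}
$$
Except with probability $\eta$, $Y$ and $X_\tau$ differ on $\Sigma\setminus F$ only.

Let $O^*$ be the observation at time $\tau+t$ obtained by restarting the dynamics from $Y$ at time $\tau$. Its second component is still $\Psi^D_{\tau+t}$. Condition on $U$ and on the rings before time $\tau$, and apply~\eqref{e:tri}. Since no site of $\Sigma\setminus F$ is ambiguous at time $t$,
\begin{equation}\label{e:star}
\tv\big((N,O),(N,O^*)\big)\le\eta+\#\Sigma\,\ee^{-L^2/2}\le C\ee^{-cL^2}.
\end{equation}
If $F$ is empty, the distribution of $O^*$ does not depend on the restriction of $\xi$ to $B$. Then~\eqref{e:star} gives $w_o(\tau+t)\le C\ee^{-cL^2}$, which proves (1).

\smallskip
\textit{Step 3: an upper bound on the information.}
Since $B\subset D$, $\Psi^D_\tau$ is a function of $G$. Thus $O^*$ is a function of $(G,U,\pi_FX_\tau)$ and of the rings after time $\tau$. As $N$ is independent of $(G,U)$,
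$$
I(N;O^*)\le I(N;G,U,\pi_FX_\tau)\le n\log\#S.
$$
By~\eqref{e:star}, the pairs $(N,O)$ and $(N,O^*)$ can be realized with the same $N$, in such a way that $\P[O\ne O^*]\le\eta$. Conditioning on whether $O=O^*$ lowers a conditional Shannon entropy by at most $\log2$. Hence the conditional entropy of $N$ given $O^*$ exceeds that of $N$ given $O$ by at most $\log2+\eta\,\#B\log2$. It follows that
\begin{equation}\label{e:upper}
I(N;O)\le C(n+1).
\end{equation}

\smallskip
\textit{Step 4: a lower bound on the information.}
Let $Q$ be the distribution of $O$, and $Q_x$ its distribution given $N_x=1$. The $N_x$ are independent and $\P[N_x=1]\ge\delta h/2$. Therefore
\begin{equation}\label{e:lower}
I(N;O)\ge\sum_{x\in B}I(N_x;O)\ge\frac{\delta h}2\sum_{x\in B}H(Q_x|Q)\ge\delta h\sum_{x\in B}\tv(Q_x,Q)^2.
\end{equation}
To sample $Q_x$, take $\Psi$ and replace the clock of the reset $(x,s)$ on $[0,h]$ by an independent copy conditioned to ring. This clock is inside $D$, so $\Psi^D_{\tau+t}$ is unchanged. With probability at least $1-\Lambda h$, no rule whose support contains $x$ rings in $\Psi$ during $[0,h]$. On this event, from time $h$ on, the modified process coincides with the process issued from $\xi^{x,s}$ and driven by $\Psi$. Consequently,
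$$
\tv\big(O^\xi_{\tau+t},O^{\xi^{x,s}}_{\tau+t}\big)\le\tv(Q_x,Q)+\theta/2.
$$
Combine this with~\eqref{e:upper} and~\eqref{e:lower}, and sum over $s$. For every $\xi$, we obtain
$$
\sum_{x\in B}\big(\gamma_x^{\tau+t}(\xi)-\theta/2\big)_+^2\le C\theta^{-1}(n+1).
$$
Integrate with respect to $\mu$. By Jensen's inequality, every site such that $\mu(\gamma_x^{\tau+t})>\theta$ contributes at least $\theta^2/4$ to the left-hand side. This proves (2).
\end{proof}

\subsection{Elimination of the ambiguous sites}\label{ss:elim}

\begin{prop}\label{p:local}
If $L$ is large, then $w_o(T)\le\ee^{-L}$.
\end{prop}

\begin{proof}[Proof of proposition~\ref{p:local}]
For $0\le j\le2d+1$, let
$$
t_j:=\tau^{3^j},\qquad R_j:=(2d+3-j)\ee^L,\qquad n_j:=\#\big(\Amb(t_j)\cap B(o,R_j)\big).
$$
Note that $2t_j\le T$. The radii between $R_j-\frac23\ee^L$ and $R_j-\frac13\ee^L$ provide at least $\ee^L/(6m)$ disjoint shells contained in $B(o,R_j)$. One of them, say $\Sigma(R)$, contains $n\le6m\ee^{-L}n_j$ sites of $\Amb(t_j)$. If $n=0$ for some $j$, part (1) of lemma~\ref{l:count} gives the result.

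Assume that $n\ge1$ for every $j$, and let $j\le2d$. If $x$ belongs to $B(o,R_{j+1})$, then $B(x,t_j^4)\subset B(o,R)$. If in addition $x$ is ambiguous at time $t_{j+1}=t_j^3$, lemma~\ref{l:worst} provides a site $y$ of $B(x,t_j^4)$ such that $\mu(\gamma_y^{2t_j})>\theta$. Part (2) of lemma~\ref{l:count} bounds the number of these sites $y$. Since $n+1\le2n$,
$$
n_{j+1}\le\kappa t_j^{4d}\cdot C\theta^{-3}\cdot12m\ee^{-L}n_j\le\ee^{-L/2}n_j.
$$
But $n_0\le C\ee^{dL}$, hence $n_{2d+1}\le C\ee^{-L/2}<1$. Thus $n=0$ for $j=2d+1$, a contradiction.
\end{proof}

\subsection{End of the proof of theorems~\ref{t:ergod}, \ref{t:contr} and~\ref{t:equiv}}\label{ss:enda}

Let $R:=T^2$. Fix $L$ so large that, for every choice of $o$, proposition~\ref{p:local} holds and
$$
8\,\#D^{+2R}\,\ee^{aT-R}\le\ee^{-L},\qquad2\kappa R^d\ee^{-L}+\ee^{aT-R}\le\tfrac14.
$$
Then fix $0<\eps_0\le\delta/2$ so small that, for every choice of $o$,
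$$
4\,\#D^{+2R}\,T\eps_0\le\ee^{-L},\qquad\ee^{aT}(\ee^{\eps_0T}-1)\le\tfrac14.
$$
Consider a perturbation of size $\eps\le\eps_0$.

\begin{lemma}\label{l:pert}
If $\xi$ and $\zeta$ differ at a single site, then $\tv\big(X'^{\,\xi}_T,X'^{\,\zeta}_T\big)\le2\ee^{-L}$.
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:pert}]
Let $o$ be this site. Construct each clock $\Psi'_i$ from $\Psi_i$, by independent thinning if $r'_i<r_i$ and by adding independent rings if $r'_i>r_i$. Let $E$ be the event that, before time $T$:
\begin{itemize}
\item $\Psi_i$ and $\Psi'_i$ coincide for every rule whose support meets $D^{+2R}$;
\item no path of $\Psi$ leads from $D$ to the complement of $D^{+R}$;
\item no path of $\Psi$ leads from the complement of $D^{+2R}$ to $D^{+R}$.
\end{itemize}
Then $1-\P[E]\le\#D^{+2R}(\eps T+2\ee^{aT-R})\le\ee^{-L}/2$.

Let $\hat X'$ be the perturbed process issued from $\xi$ with the clocks inside $D$ deleted. Assume that $E$ holds, and start from either $\xi$ or $\zeta$. By the comparison principle, $X'_T=X_T$ on $D^{+R}$. Also, $X'_T=\hat X'_T$ outside $D^{+R}$. Indeed, a path of $\Psi'$ issued from $D$ and stopped at its first exit from $D^{+R}$ uses only rules whose support meets $D^{+R}$, so it would be a path of $\Psi$.

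Now $\hat X'_T$ is a function of $\Psi^D_T$ and of the independent variables used for thinning and adding rings. Thus, on $E$, $X'_T$ equals a random configuration obtained from $O_T$ through a Markov kernel, and this kernel is the same for both initial configurations. The distance to be bounded is therefore at most $w_o(T)+2(1-\P[E])\le2\ee^{-L}$.
\end{proof}

Let $f\in\DD$ and $x\in V$, and let $f_0$ be the minimum of $f$ over all modifications on $B:=B(x,R)$. Then $0\le f-f_0\le\sum_{y\in B}\Delta_yf$. Moreover $\Delta_yf_0\le\Delta_yf$ for every $y$, and $\Delta_yf_0=0$ for $y$ in $B$. Apply lemma~\ref{l:pert} to $f-f_0$, and~\eqref{e:lip} to $f_0$. This gives $\Delta_xP'_Tf\le\sum_yk(x,y)\Delta_yf$, where
$$
k(x,y):=\begin{cases}2\ee^{-L}&\text{if }\dist(x,y)\le R,\\ \ee^{T\Gamma'}(x,y)&\text{otherwise.}\end{cases}
$$
Expanding the exponentials shows that the nonnegative matrix $\ee^{T(\Gamma+\Gamma_1)}-\ee^{T\Gamma}$ has row sums at most $\ee^{aT}(\ee^{\eps T}-1)$. By~\eqref{e:cone}, the symmetric matrix $k$ thus has row sums at most
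$$
2\kappa R^d\ee^{-L}+\ee^{aT-R}+\ee^{aT}(\ee^{\eps T}-1)\le\tfrac12.
$$
For $t=nT+u$, with $n$ an integer and $0\le u<T$, let $k_t:=k^n\ee^{u\Gamma'}$. The row sums and column sums of $k_t$ are at most $2^{-n}\ee^{(a+1)T}$. This proves the first assertion of theorem~\ref{t:contr}. The second follows from the bound on row sums, applied to indicators of local events.

By the bound on column sums, the oscillation of $P'_tf$ is at most
\begin{equation}\label{e:osc}
\sum_x\Delta_xP'_tf\le C\ee^{-ct}\sum_y\Delta_yf.
\end{equation}
For every invariant measure $\mu'$, the number $\mu'(f)$ lies between the extreme values of $P'_tf$. This gives the estimate of theorem~\ref{t:ergod}, and with it the uniqueness of $\mu'$.

As for theorem~\ref{t:equiv}, we have just shown that (1) implies (3), and the case $\eps=0$ of (3) contains (2). If (2) holds, then $(P_tf)^{[W]}\le P_tf+K\,\#W\,\ee^{-\alpha t}$ for suitable $K$ and $\alpha$, whenever $0\le f\le1$. Integration against any invariant measure gives (1). Finally, a perturbation of finite range and of size at most $\eps_0$ satisfies (FR), (PR) and (2).

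\subsection{Proof of theorem~\ref{t:corr}}\label{ss:endb}

Let $f$ be local. By lemma~\ref{l:mix}, $\mu'(P_tf)$ converges to $\mu(f)$. Since $\mu'(\LL'g)=0$ for every $g$ in $\DD$,
$$
\mu(f)-\mu'(f)=\int_0^\infty\mu'\big((\LL-\LL')P_tf\big)\,\dd t.
$$
One has $|(\LL-\LL')g|\le\eps\sum_x\Delta_xg$. The first assertion follows from~\eqref{e:osc}, applied to the unperturbed system.

For the second assertion, note that~\eqref{e:cone} holds for $\Gamma'$, with $a':=a+\ee^{\rho'}$ in place of $a$. Let $R:=\dist(W_1,W_2)/3$ and $t:=R/(2a')$, and fix an initial configuration. For $j=1,2$, let $Z_j$ be the restriction to $W_j$, at time $t$, of the perturbed process driven by the clocks inside $W_j^{+R}$ only. Then $Z_1$ and $Z_2$ are independent, and
$$
\P[Z_j\ne\pi_{W_j}X'_t]\le\#W_j\,\ee^{a't-R+\rho'}=\#W_j\,\ee^{\rho'-R/2}.
$$
It remains to apply theorem~\ref{t:ergod} at time $t$ to $W_1$, $W_2$ and $W_1\cup W_2$.

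\subsection{Logarithmic Sobolev inequalities}\label{ss:ls}

The following argument is a variant of that of Gross~\cite{Gro}. We include it to make clear that it needs neither reversibility nor a finite volume.

\begin{lemma}\label{l:ls}
Property \textup{(LS)} implies property \textup{(ED)}, with $K=1$.
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:ls}]
Inequality (LS) extends to $\DD$: freeze the coordinates outside large finite sets, and use dominated convergence. Let $f$ be local, $g:=\ee^{\alpha t}P_tf$ and $F(t):=\ee^{-\alpha t}\log\mu(\ee^g)$. The functions $g$, $\ee^g$ and $\ee^{g/2}$ belong to $\DD$, and
$$
\ee^{\alpha t}\mu(\ee^g)\,\frac{\dd F}{\dd t}=\alpha\,\Ent(\ee^g)+\mu(\ee^g\LL g).
$$
Let $u_i:=g\circ\varphi_i-g$. Since $\mu(\LL\ee^g)=0$ and $\ee^u-1-u\ge(\ee^{u/2}-1)^2$,
$$
-\mu(\ee^g\LL g)=\sum_ir_i\,\mu\big(\ee^g(\ee^{u_i}-1-u_i)\big)
\ge\sum_ir_i\,\mu\big((\ee^{g/2}\circ\varphi_i-\ee^{g/2})^2\big).
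$$
By (LS), $F$ is nonincreasing. The variational formula for relative entropy now gives
$$
\nu P_t(f)=\ee^{-\alpha t}\nu(g)\le\ee^{-\alpha t}H(\nu|\mu)+F(t)\le\ee^{-\alpha t}H(\nu|\mu)+\log\mu(\ee^f).
$$
The supremum of $\nu P_t(f)-\log\mu(\ee^f)$ over local functions is $H(\nu P_t|\mu)$.
\end{proof}

\section{Applications to nucleotide substitution models}\label{s:appli}

A DNA sequence is a configuration on $V=\Z$ with $S=\{A,T,C,G\}$. Substitution rates depend on the neighboring bases, sometimes strongly, and they also vary along the sequence. A model whose equilibrium can be computed obeys algebraic constraints, which real rates satisfy at best approximately. It is therefore useful to know that nearby models behave in the same way. This was shown in~\cite{BerPia1} near the RN+YpR class. We show it near every positive-rate model with a Markov equilibrium.

\subsection{Description of the models}\label{ss:models}

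Let $\mu$ be the distribution of a stationary Markov chain of finite order, with positive transition probabilities. Let $p(x,s,\xi)$ be the ratio of the probabilities under $\mu$ of $\xi^{x,s}$ and $\xi$, both restricted to a large interval around $x$. Consider the substitution rates
$$
c(x,s,\xi):=b(x,s,\xi)\sqrt{p(x,s,\xi)}.
$$
Here the mutability $b$ has finite range, is bounded away from $0$ and $\infty$, and satisfies $b(x,s,\xi)=b(x,\xi(x),\xi^{x,s})$. Apart from this, its dependence on the context and on the position is arbitrary. The measure $\mu$ is reversible for these rates. Models in this spirit, with a deficit of CpG dinucleotides at equilibrium, appear in~\cite{JenPed}.

By remark~\ref{r:rates}, conditions (FR) and (PR) hold. The admissible perturbations include irreversible substitutions, simultaneous substitutions of several bases, and interactions of each base with a distant partner.

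\subsection{Stability from the equilibrium alone}

The next theorem covers the models above. It also covers irreversible models with the same equilibria, and lattices of any dimension.

\begin{theorem}\label{t:appli}
Assume \textup{(FR)} and \textup{(PR)}, and assume that the system has an invariant measure $\mu$ of one of the following kinds.
\begin{enumerate}
\item A product measure.
\item On $\Z$, the distribution of a stationary Markov chain of finite order with positive transition probabilities.
\item On $\Z^d$, the Gibbs measure of a translation-invariant interaction of finite range which satisfies the Dobrushin--Shlosman mixing condition.
\end{enumerate}
Then the conclusions of theorems~\ref{t:ergod}, \ref{t:contr} and~\ref{t:corr} hold.
\end{theorem}

\begin{proof}[Proof of theorem~\ref{t:appli}]
In each case, there is a constant $C_\mu$ such that, for every local function $f$,
\begin{equation}\label{e:static}
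\Ent(f^2)\le C_\mu\sum_{x,s}\int\big(f(\xi^{x,s})-f(\xi)\big)^2\,\mu(\dd\xi).
\end{equation}
In case (3), this is the theorem of Stroock and Zegarli\'nski~\cite{StrZeg}. In case (2), $\mu$ is a one-dimensional Gibbs measure of finite range, for which~\eqref{e:static} always holds, see~\cite[Chapter 5]{GuiZeg}. In case (1), lemma~\ref{l:energy} with $n=h=1$ shows that each marginal gives mass at least $\delta\ee^{-\Lambda}$ to each state. Thus~\eqref{e:static} holds at each site with a uniform constant, and it tensorizes~\cite{DiaSal}. By (PR), \eqref{e:static} implies (LS) with $\alpha=\delta/C_\mu$.
\end{proof}

For classical systems with positive rates, case (3) confirms the stability suggested in~\cite{CraDeRSch}, throughout the Dobrushin--Shlosman regime. Case (1) shows that the exponential ergodicity proved in continuous time by Marcovici and Taati~\cite{MarTaa} persists in a neighborhood of their systems, where the invariant measure is no longer explicit.

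\subsection{Remarks}

First, theorem~\ref{t:equiv} contains the coupling approach. Suppose that the probability that $X_t^\xi(y)$ depends on $\xi$ decays exponentially in $t$, uniformly in $y$. Then~\eqref{e:cone} and a union bound give property (2) of that theorem. This is the situation for non-degenerate RN+YpR models~\cite{BerPia1}.

Second, some growth condition is necessary. For the Ising model on a regular tree, the plus boundary condition gives a logarithmic Sobolev inequality which is uniform in the volume, at every temperature~\cite{MSW}. The plus phase then satisfies (LS), although the dynamics is not ergodic at low temperature.

Third, (PR) cannot be removed from theorem~\ref{t:contr}. On $\{0,1\}^{\Z}$, flip the two endpoints of each edge simultaneously, at rate $1$. The uniform measure satisfies (LS), being the image of independent fair bits on the edges. Given $\xi$, the partial sums of $X^\xi_t-\xi$ modulo $2$ equal, up to a common constant, the parities of the numbers of rings of the edges. These parities are independent and biased. So the partial sums have the same limiting frequency of ones at $-\infty$ and at $+\infty$, and this frequency is not $\frac12$. If the process starts from $\xi$ with one site flipped, the two frequencies differ. The two distributions are thus mutually singular at all times.

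Finally, we list what is not proved here. We do not show that the exponential convergence of finite marginals in lemma~\ref{l:mix} implies (R), so we do not settle whether it suffices by itself for stability. We show that (R) is inherited by small perturbations, but not that (LS) is. The coupling behind lemma~\ref{l:pert} is not explicit, and we do not derive a perfect sampling algorithm from it. The threshold $\eps_0$ can be computed from the parameters, but it is far too small for numerical use.

\end{document}
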